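# One-sided factors of Bernoulli shifts and Wiener's representation problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wiener asked which stationary processes have the form $X_t=f(\dots,U_{t-1},U_t)$ with $U$ i.i.d. Equivalently, which endomorphisms are factors of one-sided Bernoulli shifts? We prove that no Borel criterion decides this: the representable laws form a complete analytic set, even among 1-dependent processes. We construct a finite-valued process that is finitarily isomorphic to an i.i.d. process but is not representable. In the positive direction, every weak Bernoulli process on a countable alphabet is representable. On a finite alphabet the representation can be chosen to be an isomorphism.

## 1. Introduction

Processes are indexed by $\mathbb Z$ and are stationary unless stated otherwise. Intervals are intervals of integers, $X_I=(X_t)_{t\in I}$, and logarithms are to base 2.

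A process $X$ is a *causal factor* of a process $S$ if $(f(S_{\le t}))_{t\in\mathbb Z}$ has the law of $X$ for some measurable $f$. We call $X$ *causal* if it is a causal factor of an i.i.d. process, which can always be taken uniform on $[0,1]$.

Deleting the last letter of $X_{\le0}$ defines a measure-preserving endomorphism $T_X$, and every endomorphism of a Lebesgue space arises in this way. The process $X$ is causal exactly when $T_X$ is a factor of a one-sided Bernoulli shift.

### Previous results

In the invertible theory, one condition, very weak Bernoulli, characterizes both the isomorphic copies and the factors of Bernoulli shifts [O]. Hoffman and Rudolph [HR1] found a one-sided analogue for isomorphism, the tree very weak Bernoulli condition. Jong [J] extended it from uniform endomorphisms to $\mathbf p$-endomorphisms. These results cover only tree-adapted factors.

The problem of general one-sided factors goes back to Wiener [W], who conjectured that a trivial past tail is sufficient. The main known results are these.

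- Rosenblatt [R1] proved that mixing Markov chains on countable state spaces are causal. Hanson [H] treated a class of Markov processes on general state spaces.
- Sinai [S] proved that a finite-valued i.i.d. process is a causal factor of every ergodic process of at least the same entropy. Ornstein and Weiss [OW] extended one-sided coding to Markov targets with positive transitions, and Propp [P] to all mixing Markov targets. Del Junco [dJ] constructed causal isomorphisms between Bernoulli shifts of equal entropy.
- Causal processes are Bernoulli, so K-processes that are not Bernoulli refute Wiener's conjecture [R2].

To my knowledge, a nontrivial past tail and failure of the Bernoulli property were the only known obstructions. The example in [HR2] has a Bernoulli natural extension and is not *isomorphic* to a one-sided Bernoulli shift, but that does not prevent an endomorphism from being a *factor* of one.

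### New results

Let $\mathcal P$ be the compact space of laws of processes with values in the Cantor set. A process is *1-dependent* if $X_{<0}$ and $X_{>0}$ are independent.

**Theorem A.** *The causal laws form a complete analytic subset of $\mathcal P$, and so do the causal 1-dependent laws. In particular, neither set is Borel, and some real-valued 1-dependent process is not causal.*

Thus Wiener's problem has no answer of the kind given by the very weak Bernoulli condition, which defines a Borel set. Also, none of the $\alpha$-, $\beta$-, $\rho$-, $\phi$- or $\psi$-mixing conditions, at any rate, implies causality for real-valued processes.

For finite alphabets, the natural correction of Wiener's conjecture is that every Bernoulli process is causal. This is false even within the class studied in [HR1, J].

**Theorem B.** *There is a non-causal process $X$ on eight letters that is finitarily isomorphic to the uniform i.i.d. process on four letters, and for which $T_X$ is a uniformly 4-to-1 endomorphism of entropy $\log 4$.*

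Let $\beta(g)$ be the total variation distance between the law of $(X_{\le0},X_{>g})$ and the product of its two marginals. The process is *weak Bernoulli* (or absolutely regular, or $\beta$-mixing) if $\beta(g)\to0$.

**Theorem C.** *Let $X$ be a weak Bernoulli process on a countable alphabet.*

1. *$X$ is causal.*
2. *If the alphabet is finite, $X$ is a causal factor of every finite-valued ergodic process $S$ with $h(S)\ge h(X)$.*
3. *If in addition $S$ is i.i.d. and $h(S)=h(X)$, the causal factor map can be chosen to be an isomorphism of the two-sided systems.*

Part 3 is a causal Friedman–Ornstein theorem. By part 2, if $X$ and $X'$ are finite-valued and weak Bernoulli, then $T_X$ is a factor of $T_{X'}$ if and only if $h(X)\le h(X')$. So entropy classifies these endomorphisms up to weak isomorphism, with no assumption on the probabilities of preimages (compare [J, Problem 2]).

Theorem A shows that countability cannot be dropped from Theorem C. Theorem B shows that "weak Bernoulli" cannot be replaced by "very weak Bernoulli". I do not know whether the causal laws on a fixed finite alphabet form a Borel set.

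Section 2 develops the obstruction used for Theorems A and B. Section 5, which proves Theorem C, is independent of Sections 2–4.

## 2. An obstruction to causality

In a causal representation, the noise after a remote time $-\tau$ almost determines the process near time $0$. Our examples contain data at many scales. A short list of candidates for the data at one scale will give a short list at the next, unless the code foresees fair bits. Eventually we obtain a short list for many fair bits produced before time $-\tau$, which is impossible.

Put
$$n_k=2^{8^k},\qquad m_k=n_{k-1}^2=n_k^{1/4}.$$
Levels are integers $k\ge2$. When $k$ is fixed we write $n=n_k$ and $m=m_k$.

A *key* at level $k$ is a binary string $K=(K_0,K_1,\dots)$ of some fixed length at most $n_{k+2}=n^{64}$. A *seed* is a string of $n$ bits, viewed as a pair $(a,b)$ of elements of the field $\mathbb F$ of order $2^{n/2}$. Fix a linear surjection $\pi:\mathbb F\to\mathbb F_2^m$ and define
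$$H_k(K,(a,b))=\pi\Big(a\sum_iK_ib^i\Big).$$
This is a standard almost universal hash family (compare [AGHP]). The second moment argument below is the one behind the leftover hash lemma.

Let $U$ be i.i.d., and put
$$\mathcal F_s=\sigma(U_t:t\le s),\qquad \mathcal G=\sigma(U_t:t>-\tau),$$
where $\tau$ is a positive integer. By independence, conditioning an $\mathcal F_s$-measurable variable on $\mathcal G$ is the same as conditioning it on $U_{(-\tau,s]}$. The same holds for conditioning a $\mathcal G$-measurable variable on $\mathcal F_s$. In both cases the conditional law is measurable for both $\sigma$-fields.

A *list* is a $\mathcal G$-measurable random subset of a finite set.

**Lemma 1.** *Let a key $K$ and a vector $Y\in\mathbb F_2^m$ be $\mathcal F_s$-measurable. There are a list $\mathcal K$ of at most $2^{n/2}$ keys and an $\mathcal F_s$-measurable set $\mathcal E$ of at most $2^{3n/4}$ seeds with the following property. For every random seed $z$ and every list $\Lambda$ of at most $q$ pairs,*
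$$P\big((z,H_k(K,z)+Y)\in\Lambda,\ z\notin\mathcal E,\ K\notin\mathcal K\big)\le q\,2^{1-m}.$$

*Proof.* Let $\mathcal K$ consist of the keys whose conditional probability given $\mathcal G$ is at least $2^{-n/2}$. Let $\nu$ be the conditional law of $(K,Y)$ given $\mathcal G$, restricted to keys outside $\mathcal K$ and not normalized. Let $\mathcal E$ be the set of seeds $\zeta$ such that
$$\nu\{H_k(K,\zeta)+Y=v\}>2^{1-m}\quad\text{for some }v.$$
This set is measurable for both $\mathcal F_s$ and $\mathcal G$. The stated inequality follows by conditioning on $\mathcal G$ and summing over $\Lambda$.

It remains to bound $|\mathcal E|$. For a nontrivial character $\chi$ of $\mathbb F_2^m$, put
$$\varphi_\chi(\zeta)=\int\chi(H_k(K,\zeta)+Y)\,d\nu.$$
The average of $\chi(\pi(ac))$ over $a$ vanishes unless $c=0$. The polynomials of two distinct keys agree at no more than $n^{64}$ points, and $(\nu\times\nu)\{K=K'\}\le2^{-n/2}$. Hence the average of $\varphi_\chi^2$ over all seeds is at most $(1+n^{64})2^{-n/2}$.

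If $\zeta\in\mathcal E$, Fourier inversion gives $\sum_{\chi\ne1}|\varphi_\chi(\zeta)|>1$, and therefore $\sum_{\chi\ne1}\varphi_\chi(\zeta)^2>2^{-m}$. By Markov's inequality, the density of $\mathcal E$ is at most $2^{2m}(1+n^{64})2^{-n/2}\le2^{-n/4}$. ∎

The next lemma says that a causal code has little foresight.

**Lemma 2.** *For $j\ge0$ let $B^j_t=f_j(U_{\le t})$, and suppose that each $B^j$ is a process of independent fair bits. There are an event $\Omega$ with $P(\Omega)\ge3/4$ and integers $L_j\ge1$ such that the following hold for all large $k$ and every interval $I=(s,s+n]\subset(-4n,0]$.*

*(a) If $\mathcal E$ is an $\mathcal F_s$-measurable set of at most $2^{3n/4}$ seeds, then*
$$P(\Omega,\ B^0_I\in\mathcal E)\le2^{1-n/16}.$$

*(b) If $L_j\le d\le k$ and $g_u$ is $\mathcal F_{u-d}$-measurable for each $u\in I$, then*
$$P(\Omega,\ B^j_u=g_u\text{ for all }u\in I)\le k\,e^{-n/(10k)}.$$

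*Proof.* Fix $\delta\in(0,1/40)$ so small that Hamming balls of radius $5\delta n$ in $\{0,1\}^n$ have at most $2^{n/16}$ points. Approximate $B^j_t$ by a fixed binary function $\tilde B^j_t$ of $U_{(t-L_j,t]}$, with error probability at most $\delta2^{-j-3}$.

Let $\Omega$ be the event that, for all $j$ and $r$, the sequences $B^j$ and $\tilde B^j$ differ at no more than $\delta r$ points of $(-r,0]$. The maximal ergodic inequality gives $P(\Omega)\ge3/4$. On $\Omega$ they differ at no more than $4\delta n$ points of $I$.

(a) Let $\tilde z$ be $\tilde B^0_I$ with its first $L_0$ entries replaced by zeros. It is independent of $\mathcal F_s$. For large $k$, it is within distance $5\delta n$ of $B^0_I$ on $\Omega$.

Call a word $w$ *common* if $P(\tilde z=w)>2^{-7n/8}$. There are at most $2^{7n/8}$ common words. Since $B^0_I$ is uniform,
$$P(\Omega,\ \tilde z\text{ is common})\le2^{7n/8+n/16-n}=2^{-n/16}.$$
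By independence, the probability that $\tilde z$ is not common and lies within $5\delta n$ of $\mathcal E$ is at most $2^{3n/4+n/16-7n/8}=2^{-n/16}$.

(b) On the event in question, $\tilde B^j_u=g_u$ for at least $9/10$ of the points of $I$. The same then holds within some residue class modulo $d$. But $\tilde B^j_u$ is independent of $\mathcal F_{u-d}$, so $P(\tilde B^j_u=g_u\mid\mathcal F_{u-d})\le0.6$. The Azuma–Hoeffding inequality bounds the probability for each class by $\exp(-0.18\lfloor n/k\rfloor)$. ∎

**Lemma 3.** *In the setting of Lemma 2, let $D_k$ be finite-valued functions of $U$. Suppose that $D_k$ determines $B^0$ on a fixed interval of length $n_k$ in $(-\infty,0]$. Then the following statement is false.*

> $(\ast)$ *There are $k_1$ and a summable sequence $(\varepsilon_k)$ such that, for all $\tau$, all $k\ge k_1$ and every list $\Lambda$ with $|\Lambda|\le2^{n_{k-1}}$, some list $\Lambda'$ with $|\Lambda'|\le2^{n_k}$ satisfies*
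> $$P(\Omega,\ D_k\in\Lambda,\ D_{k+1}\notin\Lambda')\le\varepsilon_k.$$

*Proof.* Assume $(\ast)$. Choose $k_0\ge k_1$ with $\sum_{k\ge k_0}\varepsilon_k<1/4$. Then choose $\tau$ so large that $D_{k_0}$ equals a $\mathcal G$-measurable variable with probability at least $3/4$. Starting from this one-element list, $(\ast)$ gives lists $\Lambda_k$ with
$$|\Lambda_k|\le2^{n_{k-1}},\qquad P(D_k\in\Lambda_k)\ge1/4\qquad(k\ge k_0).$$
However, $D_k$ determines at least $n_k-\tau$ independent fair bits that are $\mathcal F_{-\tau}$-measurable, and hence independent of $\mathcal G$. So $P(D_k\in\Lambda_k)\le2^{n_{k-1}-n_k+\tau}\to0$, a contradiction. ∎

## 3. Proof of Theorem B

### The process

Let $B_t,R_t$ $(t\in\mathbb Z)$ be independent fair bits. Let $\kappa_t$ be the number of consecutive zeros of $B$ immediately before time $t$, so that $P(\kappa_t=k)=2^{-k-1}$. Define
$$V_t=\begin{cases}R_{t-2n_k}&\text{if }\kappa_t=\kappa_{t-2n_k}=k\ge2,\\0&\text{otherwise.}\end{cases}$$

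Define $\ell_k$ by $2^{\ell_k+1}=m_k^3$, and call $r$ a *$k$-marker* if $\kappa_r=\ell_k$. For every $r$ put
$$K_{k,r}=(B,V)_{(r-4n_{k+1},\,r]},\qquad z_{k,r}=B_{(r+m_k,\,r+m_k+n_k]}.$$
Suppose that $\kappa_u=k\ge2$ and that $[u-m_k,u)$ contains a $k$-marker. Let $r$ be the last such marker, and let $C_u$ be bit number $u-r$ of $H_k(K_{k,r},z_{k,r})$. In all other cases let $C_u=0$. Finally put
$$Z_t=R_t+C_t\pmod 2,\qquad X_t=(B_t,Z_t,V_t).$$

The map $(B,R)\mapsto X$ is finitary. So is its inverse, because $R=Z+C$ and $C$ is a finitary function of $(B,V)$. In particular $h(X)=\log4$.

### The endomorphism is uniformly 4-to-1

Fix $t$. Call a time $u<t$ *settled* if $\kappa_u<2$ or $u+2n_{\kappa_u}\le t$. The set of settled times is determined by $B_{<t}$. The sequence $V_{\le t}$ is determined by $B_{<t}$ and the bits $R_u$ at settled times.

For settled $u$, the bit $C_u$ is determined by $(B,V)_{<t}$, so $R_u=Z_u+C_u$ is determined by $X_{<t}$. Hence $V_t$ is a function of $X_{<t}$.

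For $u\le t$ put $Z^*_u=R_u$ if $u$ is settled, and $Z^*_u=Z_u$ otherwise. Given $B$ and the settled bits of $R$, all $C_u$ with $u\le t$ are fixed. So the $Z^*_u$ are independent fair bits, independent of $B$. Since $X_{<t}$ is a function of $(B,Z^*)_{<t}$, the pair $(B_t,Z_t)$ is uniform and independent of $X_{<t}$. Thus, given its past, $X_t$ takes four values, each with probability $1/4$.

### The process is not causal

Suppose that $X_t=f(U_{\le t})$. Apply Lemma 2 with every $B^j$ equal to $B$, and put $D_k=(B,V)_{(-4n_k,0]}$. We prove $(\ast)$, contradicting Lemma 3.

Let $J=(-7n/2,-5n/2]$. For $r\in J$ put
$$I_r=\{u\in(r,r+m]:\kappa_u=\kappa_{u+2n}=k\}.$$
The data $D_k$ determine $I_r$, the seed $z_{k,r}$, and the bits $V_{u+2n}$ for $u\in I_r$.

Call $r$ *good* if it is a $k$-marker, there is no $k$-marker in $(r,r+m]$, and $|I_r|\ge2n_{k-1}$. The probability that $J$ has no good point is summable in $k$, by three estimates.

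- The probability that $J$ contains no $k$-marker is at most $(1-m^{-3})^{\lfloor m^4/(\ell_k+1)\rfloor}$.
- Two distinct marker events are either disjoint or independent. So the probability that a marker in $J$ is followed by another within $m$ steps is at most $nm\cdot m^{-6}=1/m$.
- Each $|I_r|$ dominates a binomial variable with parameters $\lfloor m/(k+1)\rfloor$ and $4^{-k-1}$. For large $k$ its mean is at least $4n_{k-1}$. By Chernoff's bound, the probability that $|I_r|<2n_{k-1}$ for some $r\in J$ is at most $ne^{-n_{k-1}/2}$.

If $r$ is good, then for each $u\in I_r$, bit number $u-r$ of
$$H_k(K_{k,r},z_{k,r})+Z_{(r,r+m]}\tag{1}$$
equals $R_u=V_{u+2n}$.

Let $\Lambda$ be a list with $|\Lambda|\le2^{n_{k-1}}$. If $D_k\in\Lambda$ and $r$ is good, then the pair consisting of $z_{k,r}$ and the vector (1) lies in a list, depending on $r$, of size at most $2^{n_{k-1}}2^{m-2n_{k-1}}$.

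Apply Lemma 1 with $s=r+m$, $K=K_{k,r}$ and $Y=Z_{(r,r+m]}$, and then Lemma 2(a). This gives a list $\mathcal K_r$ of at most $2^{n/2}$ keys such that
$$P(\Omega,\ D_k\in\Lambda,\ r\text{ good},\ K_{k,r}\notin\mathcal K_r)\le2^{1-n_{k-1}}+2^{1-n/16}.$$
The sum of these bounds over $r\in J$ is summable in $k$.

Finally, $D_{k+1}$ is determined by $D_k$, $r$ and $K_{k,r}$. Let these range over $\Lambda$, $J$ and $\mathcal K_r$. We obtain a list $\Lambda'$ of size at most $2^{n_{k-1}}\,n\,2^{n/2}\le2^n$, which satisfies $(\ast)$. ∎

## 4. Proof of Theorem A

Consider arrays $d=(d(k,j))_{k\ge2,\,1\le j\le k}$ with $d(k,j)\in\{0,\dots,k\}$. Call $d$ *tame* if there is $f:\{1,2,\dots\}\to\{0,1,\dots\}$ such that, for infinitely many $k$,
$$d(k,j)\le f(j)\quad\text{for all }j\le k.\tag{2}$$
We construct 1-dependent laws $\mu_d$, depending continuously on $d$, such that $\mu_d$ is causal if and only if $d$ is tame. The number $f(j)$ will measure how far ahead the code knows the $j$-th of infinitely many streams of fair bits.

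### The processes

A *constraint* of level $k$ is a tuple $c=(k,t,u,j)$ with $t\in\mathbb Z$, $u\in(t-n_k,t]$ and $1\le j\le k$. Its interval is
$$I_c=(t-3n_k-3n_{k+1},\,u].$$
For each $v\in I_c$ it has a *share* $\xi_{c,v}\in\mathbb F_2^{m_k}$, displayed at time $v$.

The letter $X_v$ consists of bits $B^j_v$ $(j\ge0)$ and all shares displayed at time $v$, indexed by $(k,t-v,u-v,j)$. So the alphabet is a Cantor set that does not depend on $d$.

Define
$$\eta_c=\sum_{u-d(k,j)<v\le u}\xi_{c,v},\qquad z_{k,t}=B^0_{(t-3n_k,\,t-2n_k]},$$
$$D_{k,t}=\big(z_{k,t},(\eta_{(k,t,u,j)})_{u,j}\big),\qquad e_{k,t}=H_k(D_{k+1,\,t-3n_k},\,z_{k,t}).$$
Then $D_{k,t}$ is a function of $X_{(t-3n_k,t]}$, and $e_{k,t}$ is a function of $X_{\le t-2n_k}$. The equation of the constraint $c$ is
$$\sum_{v\in I_c}\xi_{c,v}=B^j_u\,e_{k,t}.\tag{3}$$
Its right side involves only $B$ and shares of level $k+1$, all at times in $I_c$.

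We take all the $B^j_v$ to be independent fair bits. Consider the following rule.

> $(P_k)$ Given $B$ and all shares of levels above $k$, the families $(\xi_{c,v})_{v\in I_c}$ of level $k$ are independent, and each is uniform on the solutions of (3).

Any proper subfamily of a uniform solution of (3) consists of independent uniform vectors. Let $E\subset\mathbb Z$ be finite, and choose $N$ with $n_N>|E|$. If all the rules $(P_k)$ hold, the law of $X_E$ is therefore given by this recipe:

1. Sample the bits of $B$ and the shares of levels at least $N$ in $E$, independently and uniformly.
2. For $k=N-1,\dots,2$, sample the shares of level $k$ in $E$ uniformly, subject only to the equations with $I_c\subset E$.

A law with these marginals exists. Let $\mu^N$ be obtained by sampling levels at least $N$ independently and uniformly on all of $\mathbb Z$, and then applying $(P_{N-1}),\dots,(P_2)$. For each finite $E$ and all large $N$, the law of $X_E$ under $\mu^N$ is given by the recipe. Put $\mu_d=\lim_N\mu^N$.

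The law $\mu_d$ is stationary and satisfies all equations (3) almost surely. It is continuous in $d$, since the recipe uses only finitely many entries of $d$. If $0\notin E$, no interval contained in $E$ meets both sides of $0$, so the recipe runs independently on the two sides. Hence $\mu_d$ is 1-dependent.

### Tame implies causal

Call a level *clean* if it satisfies (2), and set $f(0)=0$. The *pivot* of a constraint $c=(k,t,u,j)$ is its share at time $u-d(k,j)$ if $k$ is clean, and its share at time $u$ otherwise. In both cases the pivot is displayed no earlier than $t-2n_k$ and no earlier than $u-f(j)$.

Let $U_v$ consist of the following independent uniform variables:

- the bits $B^j_{v+f(j)}$ for $j\ge0$;
- the non-pivot shares of all constraints whose interval begins at $v$.

We define the pivots by (3), as follows. At a clean level, $D_{k,t}$ involves no pivot, so it is a fixed function of $U_{\le t}$.

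Now suppose that $D_{k+1,t}$ is a fixed function of $U_{\le t}$ for all $t$. Then $e_{k,t}$ is a function of $U_{\le t-2n_k}$. So (3) determines each pivot of level $k$ from the noise available when that pivot is displayed. In particular, $D_{k,t}$ is a fixed function of $U_{\le t}$.

Descending from arbitrarily high clean levels defines all shares, and the resulting process is a causal function of $U$. The shares of levels above $k$ depend only on $B$ and on non-pivot shares of levels above $k$. Hence every rule $(P_k)$ holds, and the process has law $\mu_d$.

### Causal implies tame

Suppose that $X$ has law $\mu_d$ and is a causal function of an i.i.d. process $U$, but that $d$ is not tame. Take $\Omega$ and $L_j$ from Lemma 2. Since $j\mapsto L_j$ does not witness tameness, for every large $k$ there is $j\in\{1,\dots,k\}$ with $d(k,j)>L_j$.

Put $t_2=0$, $t_{k+1}=t_k-3n_k$ and $D_k=D_{k,t_k}$. Note that $(t_{k+1},t_k]\subset(-4n_k,0]$. We prove $(\ast)$.

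Fix a large $k$ and such a $j$. Write $d_0=d(k,j)$, $e=e_{k,t_k}$, $z=z_{k,t_k}$ and $I=(t_k-n,t_k]$. For $u\in I$ write $\eta_u=\eta_{(k,t_k,u,j)}$. By (3),
$$\eta_u=Y_u+B^j_u\,e,$$
where $Y_u$ is the sum of the shares of this constraint displayed up to time $u-d_0$. Both $Y_u$ and $e$ are $\mathcal F_{u-d_0}$-measurable.

Let $\Lambda$ be a list of at most $q=2^{n_{k-1}}$ candidates for $D_k$, and let $\Lambda_u$ be the set of their $\eta_u$-coordinates. Put
$$M_u=\{w:P(w\in\Lambda_u\mid\mathcal F_{u-d_0})\ge n^{-2}\}.$$
This is an $\mathcal F_{u-d_0}$-measurable list with at most $qn^2$ elements.

For any $\mathcal F_{u-d_0}$-measurable vector $w$, we have $P(w\in\Lambda_u\setminus M_u)\le n^{-2}$. Apply this to $w=Y_u$ and $w=Y_u+e$. Outside an event of probability $2/n$, the relation $D_k\in\Lambda$ then implies
$$\eta_u\in M_u\quad\text{for all }u\in I.\tag{4}$$

Define a guess $g_u$ to be $0$ if $Y_u\in M_u$, and $1$ otherwise. Suppose that (4) holds and $g_u\ne B^j_u$. Then $B^j_u=1$ and $g_u=0$. So both $Y_u$ and $Y_u+e$ lie in $M_u$, and hence $e\in M_u+M_u$.

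By Lemma 2(b), the probability that $\Omega$ occurs and all guesses are right is at most $k\exp(-n/(10k))$. Apart from these two exceptional events, on $\Omega\cap\{D_k\in\Lambda\}$ the vector $e$ lies in $\bigcup_{u\in I}(M_u+M_u)$. Since $D_k$ determines $z$, the pair $(z,e)$ then lies in a list of size at most $q\cdot n(qn^2)^2=q^3n^5$.

Now $e=H_k(D_{k+1},z)$. With $s=t_{k+1}$, the key $D_{k+1}$ is $\mathcal F_s$-measurable and $z=B^0_{(s,s+n]}$. Lemma 1 with $Y=0$, together with Lemma 2(a), gives a list $\Lambda'$ of size at most $2^{n/2}$ such that
$$P(\Omega,\ D_k\in\Lambda,\ D_{k+1}\notin\Lambda')\le\frac2n+k\exp\Big(-\frac n{10k}\Big)+q^3n^52^{1-m}+2^{1-n/16}.$$
The right side is summable in $k$, because $m=n_{k-1}^2$. This proves $(\ast)$ and contradicts Lemma 3.

### Completeness

The measurable maps from $[0,1]^{\mathbb Z_{\le0}}$ to the Cantor set, modulo null sets, form a Polish space under convergence in probability. The law of the coded process depends continuously on the map. So the set of causal laws is analytic. The 1-dependent laws form a closed set.

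The trees on $\{0,1,\dots\}$ that have an infinite branch form a complete analytic set [K, §27]. Enumerate the nonempty finite sequences as $w_2,w_3,\dots$, without repetition, in order of length plus sum. Then the length and the entries of $w_k$ are at most $k$.

Given a tree $\mathcal T$, define an array $d_{\mathcal T}$. If $w_k\in\mathcal T$, row $k$ is $w_k$ padded with zeros. Otherwise row $k$ is $(k,0,\dots,0)$.

An infinite branch of $\mathcal T$ witnesses that $d_{\mathcal T}$ is tame. Conversely, a witness $f$ dominates only finitely many rows of the second kind. So it dominates infinitely many nodes of $\mathcal T$. These nodes form a finitely branching tree, and König's lemma gives an infinite branch.

Thus $\mathcal T\mapsto\mu_{d_{\mathcal T}}$ is a continuous map into the 1-dependent laws, and its value is causal exactly when $\mathcal T$ has an infinite branch. ∎

## 5. Proof of Theorem C

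Let $X$ be weak Bernoulli on a countable alphabet $A$, with law $\mu$. In particular $X$ is ergodic. We use the category method of Burton and Rothstein (see [BKS]) on a space of causal joinings.

### Splicing

The weak Bernoulli property lets us attach an independent future to a given past. The result has exactly the right law, and foresight is needed only at the start.

**Lemma 4.** *For every $\varepsilon\in(0,1)$ there are an integer $\ell$ and a measurable randomized procedure as follows. From $x=(x_t)_{t\le0}$ and $y=(y_t)_{t\ge1}$ it produces $y'=(y'_t)_{t\ge1}$. The letter $y'_t$ depends only on $x$, on $y_1,\dots,y_{\max(t,\ell)}$ and on auxiliary randomness. If $x$ and $y$ are independent, with the laws of $X_{\le0}$ and $X_{\ge1}$, then $(x,y')$ has law $\mu$ and*
$$P(y'_t=y_t\text{ for all }t>\ell)\ge1-\varepsilon.$$

*Proof.* Put $\delta=\varepsilon/2$, and choose $g$ with $\beta(g)<\delta^2/2$. For $g<\ell\le\infty$, let $r_\ell$ be an everywhere defined version of the conditional law of $X_{[1,g]}$ given $X_{\le0}$ and $X_{(g,\ell]}$. Since $A^g$ is countable, martingale convergence and Scheffé's lemma give $E\|r_\ell-r_\infty\|_{TV}<\delta^2/2$ for some finite $\ell$.

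Obtain $\tilde y$ from $y$ by resampling its first $g$ letters from $r_\ell(\cdot\mid x,y_{(g,\ell]})$. The law of $(x,\tilde y)$ is within $\delta^2$ of $\mu$. Let $\nu_x$ be the conditional law of $\tilde y$ given $x$, and let $\mu_x$ be that of $X_{\ge1}$ given $X_{\le0}=x$. Then
$$E\|\nu_x-\mu_x\|_{TV}\le\delta^2.$$

We now remove the remaining error. Fix $x$, put $c=1-\delta$, and write $[w]$ for the cylinder of a word $w$. Call $w$ *safe* if $\mu_x[w']\ge c\,\nu_x[w']$ for every prefix $w'$ of $w$, including $w$ itself. Put
$$\rho(w)=\mu_x[w]-c\,\nu_x[w]\,1_{\{w\text{ safe}\}}\ge0.$$

The procedure starts in *copy mode* with probability $c$, and otherwise in *free mode*. Suppose that it has output the word $w$.

- In copy mode, it outputs the next letter of $\tilde y$ if the resulting word is safe. Otherwise it switches permanently to free mode before producing the next letter.
- In free mode, it outputs $a$ with probability proportional to $\rho(wa)$.

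We claim that the probability of outputting $w$ and being in copy mode is $c\,\nu_x[w]1_{\{w\text{ safe}\}}$, and that the probability of outputting $w$ and being in free mode is $\rho(w)$. The first assertion is immediate, and the second holds for the empty word. If both hold for $w$, then the mass in free mode after the next switching decision is
$$\mu_x[w]-\sum_ac\,\nu_x[wa]1_{\{wa\text{ safe}\}}=\sum_a\rho(wa).$$
This proves the second assertion for each $wa$. So the output has law $\mu_x$.

Let $F$ be the set of sequences with an unsafe prefix. Decomposing according to the shortest such prefix gives $\mu_x(F)\le c\,\nu_x(F)$. Hence $\delta\,\nu_x(F)\le\|\nu_x-\mu_x\|_{TV}$. The probability of ever being in free mode is therefore at most $\delta+E\nu_x(F)\le2\delta$. ∎

### Causal joinings

Let $S$ be i.i.d. with marginal $p$. We treat two cases together.

- **(a)** $p$ is uniform on $[0,1]$.
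- **(b)** Both alphabets are finite, $H(p)\ge h(X)$ and $H(p)>0$.

A joining of $S$ and $X$ is *causal* if $S_1$ is independent of $(S,X)_{\le0}$.

The joinings form a compact metrizable space in the weak topology. Because the marginals are fixed, $\lambda\mapsto\lambda(E\times F)$ is continuous for all measurable $E$ and $F$. Causality is a closed condition, and ergodicity is a $G_\delta$ condition. So the set $\mathcal J$ of ergodic causal joinings is a Polish space. It contains the product joining.

**Proposition 5.** *For a residual set of $\lambda\in\mathcal J$, the letter $X_0$ is almost surely a function of $S_{\le0}$.*

*Proof.* For $\alpha>0$, the set of $\lambda\in\mathcal J$ such that $\lambda(X_0\ne f(S_{\le0}))<\alpha$ for some measurable $f$ is open. By Baire's theorem it suffices to prove that each of these sets is dense.

Fix $\lambda\in\mathcal J$, an integer $r$ and $\varepsilon\in(0,1)$. We shall find $\lambda'\in\mathcal J$ with two properties:

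- its marginal on $[1,r]$ is within $(2r+1)\varepsilon$ of that of $\lambda$ in total variation;
- $\lambda'(X_0\ne f(S_{\le0}))\le4\varepsilon$ for some $f$.

Take $\ell$ from Lemma 4. Choose an integer $M$ and $\gamma>0$ with $M/((M+1)(1+\gamma))>1-\varepsilon$. Let $N$ be large, and put $G=\lceil\gamma N\rceil$.

*Step 1: a schedule determined by the source.* A *frame* consists of $\ell$ preview positions, then $N$ main positions, then $G$ spare positions. Fix a set $\Sigma_1$ of letters with $0<p(\Sigma_1)<1$. A *cycle* consists of frames numbered $0,\dots,M$, followed by a wait. The wait ends with its first position at which $S$ lies in $\Sigma_1$, and then the next cycle starts.

After $(M+1)(\ell+N+G)$ consecutive letters outside $\Sigma_1$, this rule is waiting, whatever its earlier state. Such runs occur arbitrarily far in the past. So the rule defines a stationary schedule in which the role of position $t$ is a function of $S_{<t}$. The rule never reads letters inside frames. Hence, given the whole schedule, those letters are i.i.d. with law $p$.

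Call frames $1,\dots,M$ *active*. For large $N$, with probability greater than $1-\varepsilon$, the window $[1,r]$ lies within the last $N-\ell$ main positions of an active frame.

In frame $i$ of a cycle, let $\sigma^i$ be the word formed by the $\ell$ preview letters followed by the last $N-\ell$ main letters. Let $\omega^i$ be the word of spare letters.

*Step 2: independent output blocks.* Let $\lambda_N$ be the marginal of $\lambda$ on $[1,N]$. By causality, its conditional law of $y\in A^N$ given the source word $\sigma$ has the form
$$q(y\mid\sigma)=\prod_{t=1}^Nq_t(y_t\mid\sigma_{[1,t]},y_{[1,t)}).$$
Partition $[0,1)$ lexicographically into intervals of lengths $q(y\mid\sigma)$. Let $F(\sigma,w)$ be the word whose interval contains $w$; this is the interval algorithm of [HH]. The first $t$ letters of $F(\sigma,w)$ depend only on $w$ and $\sigma_{[1,t]}$.

In each cycle we put $y^i=F(\sigma^i,W^i)$ for $1\le i\le M$. In case (a), $W^i$ is the first spare letter of frame $i-1$.

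In case (b) we recycle unused randomness. Partition $[0,1)$ into intervals indexed by the pairs $(\sigma,\omega)$. For $i=1$ their lengths are $p^N(\sigma)p^G(\omega)$. For $i>1$ their lengths are $\lambda_N(\sigma\mid y^{i-1})p^G(\omega)$. Using auxiliary randomness, let $W^i$ be uniform in the interval $J^i$ indexed by $(\sigma^{i-1},\omega^{i-1})$.

Condition on the schedule. By induction, in both cases, $W^i$ is uniform and independent of $y^1,\dots,y^{i-1}$, and these variables are jointly independent of frame $i$. Consequently each pair $(\sigma^i,y^i)$ has law $\lambda_N$, and the words $y^i$, over all active frames of all cycles, are independent.

Using more auxiliary randomness, extend each $y^i$ independently to an infinite sequence with the law of $X_{\ge1}$. Call the first main position of an active frame a *cut*. Define a process $Y$ by writing out $y^i$ from its cut until just before the next cut.

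We take the auxiliary randomness from an independent i.i.d. process, so $(S,Y)$ is stationary and ergodic. By Step 1, its marginal on $[1,r]$ is within $\varepsilon$ of that of $\lambda$.

*Step 3: the source almost determines $Y$.* In case (a), the letter of $Y$ at a main position $t$ of an active frame is already a function of $S_{\le t}$.

In case (b), repeat Step 2 using left endpoints in place of uniform points. This gives $\hat W^i$ and $\hat y^i=F(\sigma^i,\hat W^i)$, which involve no auxiliary randomness.

Put $a=h(\lambda)-H(p)$ and $b=\gamma H(p)/3$. Since $h(X)\le H(p)$ and $h(\lambda)\le H(p)+h(X)$, we have
$$H(p)\ge a,\qquad h(\lambda)-h(X)\ge a.$$
By the Shannon–McMillan theorem, the following limits hold in probability:
$$-\tfrac1N\log q(y^i\mid\sigma^i)\to a,\qquad
-\tfrac1N\log|J^i|\to\begin{cases}H(p)+3b,&i=1,\\ h(\lambda)-h(X)+3b,&i>1.\end{cases}$$
So, with probability tending to one,
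$$q(y^i\mid\sigma^i)\ge2^{-N(a+b)},\qquad|J^i|\le2^{-N(a+2b)}.$$

If $i=1$, or if $\hat y^{i-1}=y^{i-1}$, then $0\le W^i-\hat W^i\le|J^i|$. Given $(\sigma^i,y^i)$, the point $W^i$ is uniform in an interval of length $q(y^i\mid\sigma^i)$ on which $F(\sigma^i,\cdot)$ is constant. Therefore the probability that the first disagreement between $\hat y$ and $y$ occurs in frame $i$ is at most $2^{-Nb}+o(1)$.

Since $M$ is fixed, for large $N$ there is in both cases a function $f$ with
$$P(Y_0\ne f(S_{\le0}))\le2\varepsilon.$$

*Step 4: restoring the exact law.* We build a process $X'$ whose joint law with $(S,Y)$ need not be stationary. Before the first cut after time $0$, let $X'$ agree with an independent sample from $\mu$. At that cut and each later one, apply Lemma 4 to the past of $X'$ and the current sequence $y^i$. Use the output until just before the next cut.

Given the schedule, the two inputs at each cut are independent and have the required laws. So $X'$ has law $\mu$, and
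$$\limsup_{t\to\infty}P(X'_t\ne Y_t)\le2\varepsilon.$$

The preview positions make the first $\ell$ letters of $y^i$ available before its cut. Each later letter is available when it is needed. Thus $(Y,X')_{\le t}$ is a function of $S_{\le t}$ and auxiliary randomness. It follows that $S_{t+1}$ is independent of $(S,Y,X')_{\le t}$ for every $t$.

Take a weak limit point of the Cesàro averages of the forward shifts of the law of $(S,Y,X')$. It is stationary and has the same $(S,Y)$-marginal and $X'$-marginal. It retains the independence property, and it satisfies $P(X'_0\ne Y_0)\le2\varepsilon$.

Almost every ergodic component has those same two marginals, because they are ergodic. Almost every component also retains the independence property, because invariant events are measurable with respect to the joint past. Choose such a component with $P(X'_0\ne Y_0)\le2\varepsilon$. Its $(S,X')$-marginal is the required $\lambda'$. ∎

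### Parts 1 and 2

Case (a) of Proposition 5 proves part 1.

A finite-valued weak Bernoulli process of entropy zero is constant, so in parts 2 and 3 we may assume $h(X)>0$. Choose a finite probability vector $p$ with $H(p)=h(X)$.

Sinai's one-sided theorem [S, OW] states that an ergodic endomorphism of entropy at least $H(p)$ has the one-sided Bernoulli shift with distribution $p$ as a factor. Composing this factor map with the one from case (b) proves part 2.

### Part 3

Assume case (b), with $H(p)=h(X)$. We use two published results.

- A finite-valued weak Bernoulli process is isomorphic to a Bernoulli shift [FO].
- For two Bernoulli systems of equal finite entropy, the graphs of isomorphisms are dense among their ergodic joinings. This is the Burton–Rothstein form of Ornstein's theorem; see [Ru, Chapter 7] and [BKS].

For $\alpha>0$, let $\mathcal O_\alpha$ be the open set of $\lambda\in\mathcal J$ such that $\lambda(S_0\ne\psi(X))<\alpha$ for some measurable function $\psi$ of the whole sequence $X$. We show that $\mathcal O_\alpha$ is dense.

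By Proposition 5, it suffices to approximate a joining $\lambda$ under which $X_0=f(S_{\le0})$. Given a small $\eta>0$, choose an ergodic joining $\lambda'$ close to $\lambda$ that is the graph of an isomorphism and satisfies $\lambda'(X_0\ne f(S_{\le0}))<\eta$. Under $\lambda'$ we have $S_0=\psi(X)$ for some $\psi$.

The joining $\lambda'$ need not be causal, but it is nearly so. Indeed,
$$H(p)\le h(\lambda')=H\big(S_0\mid(S,X)_{<0}\big)+H\big(X_0\mid S_{\le0},X_{<0}\big).$$
By Fano's inequality, the last term is at most a quantity $\theta(\eta)$ that tends to $0$ with $\eta$. By Pinsker's inequality, the conditional law of $S_0$ given $(S,X)_{<0}$ is at expected total variation distance at most $\sqrt{\theta(\eta)}$ from $p$.

Let $\Theta$ be an independent i.i.d. uniform process. By maximal coupling, define $S^*_t$ as a fixed function of $(S,X)_{<t}$, $S_t$ and $\Theta_t$, so that its conditional law given $(S,X,\Theta)_{<t}$ is $p$ and
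$$P(S^*_t\ne S_t)\le\sqrt{\theta(\eta)}.$$

The law of $(S^*,X)$ is a causal joining. It is ergodic, being a factor of the product of $\lambda'$ with an i.i.d. process. For small $\eta$ it is close to $\lambda'$ and belongs to $\mathcal O_\alpha$. This proves density.

By Baire's theorem, some joining satisfies the conclusion of Proposition 5 and lies in $\mathcal O_{1/i}$ for every $i$. Under it, $X_0$ is a function of $S_{\le0}$ and $S_0$ is a function of $X$. It is the graph of a causal isomorphism. ∎
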